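\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\hB}{\widehat{B}_\Gamma}
\newcommand{\per}{\mathcal{A}^{\mathrm{per}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
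\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Affine Braid Groups Act Faithfully on Quiver Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the affine braid group action of Cautis, Kamnitzer and Licata on the derived categories of Nakajima quiver varieties is faithful for every graph. It is already faithful on equivariant K-theory. These groups include the double affine braid groups modulo their centres. We solve their word problem and show that their pure subgroups are residually torsion-free nilpotent.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Braid group actions via quiver varieties}

Let $\Gamma$ be a finite graph without loops or multiple edges and let $\g$ be its Kac-Moody algebra. Nakajima \cite{Nak} made the quantum loop algebra $U_q(L\g)$ act on the equivariant K-theory of the quiver varieties $\M(v,w)$. Cautis, Kamnitzer and Licata \cite{CKL} lifted the action of $U_q(\g)$ to derived categories. From this they obtained an action of a group $\hB$, generated by Chuang-Rouquier complexes and tautological line bundles. One motivation was the conjecture of Braverman, Maulik and Okounkov \cite{BMO} that quantum monodromy lifts to derived equivalences.

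If $\Gamma$ is Dynkin, $\hB$ is an extended affine braid group. Otherwise it is one of van der Lek's extended Artin groups \cite{vdL}, which are not given by Artin presentations. For affine $\Gamma$ it is essentially the double affine braid group.

This paper shows that the equivalences of \cite{CKL} satisfy no relations other than those of $\hB$, and that passing to K-theory creates no new ones (Theorem \ref{thm:main}). The theorem concerns all framings $w$ together. We make no claim about a single quiver variety.

\subsection{Earlier work}

Faithfulness of categorical braid group actions was proved by Khovanov and Seidel \cite{KhS} in type $A$, by Brav and Thomas \cite{BT} in types $ADE$, and by Ishii, Ueda and Uehara \cite{IUU} in affine type $A$. Kashiwara, Kim, Oh and Park \cite{KKOP} proved a faithfulness theorem for the ordinary braid group acting on bosonic extensions. More recently, categorical actions were used in \cite{O} to prove the $K(\pi,1)$ conjecture for all Artin groups.

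Much less is known about $\hB$. Its action on $U_q(L\g)$ was constructed by Beck \cite{Be} in finite type, by Miki in affine type $A$, and by Laurie \cite{La} in general. The word problem for double affine Artin groups has recently been solved in types $A$ and $C$ \cite{DA}.

\subsection{Stokes data}

The proof takes place in a classical limit. The group $\hB$ is the orbifold fundamental group of a space of central charges, so it acts by Kontsevich-Soibelman wall-crossing \cite{KS} on Stokes data for $\g[t^{\pm1}]$. In finite type, the relation between Stokes data and quantum Weyl groups is due to De Concini, Kac and Procesi and to Boalch \cite{Bo}.

In section \ref{sec:stokes} we let the phases of the Stokes factors run over the real line. This is a classical analogue of a bosonic extension. In section \ref{sec:leading} we show that the transforms of the generators have leading terms which behave like Harder-Narasimhan filtrations of spherical objects. In section \ref{sec:connected} we use the top of this filtration as a height function and prove that its sublevel sets are connected. Section \ref{sec:faithful} deduces faithfulness on Stokes data, and section \ref{sec:limit} returns to quiver varieties.

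The use of a top layer as a height goes back to \cite{BT,BB}. The vertices of our polyhedron $P$ are suggested by the harmonic heights of \cite{O}. For a related approach through convexity of masses, see \cite{FLL}. We use no results from these four papers.

\section{The affine braid group action}

\subsection{The group}

Let $I$ be the set of vertices of $\Gamma$, let $Q$ be the root lattice, and put $c_{ij}=\la\alpha_i,\alpha_j\ra$. The group $\hB$ has generators $T_i,\Theta_i$ for $i\in I$ and the following relations.
\begin{enumerate}
\item $T_iT_j=T_jT_i$ if $c_{ij}=0$, and $T_iT_jT_i=T_jT_iT_j$ if $c_{ij}=-1$.
\item $\Theta_i\Theta_j=\Theta_j\Theta_i$, and $T_i\Theta_j=\Theta_jT_i$ for $i\ne j$.
\item $T_i\Theta_i^{-1}T_i=\Theta_i\prod_{c_{ij}=-1}\Theta_j^{-1}$.
\end{enumerate}
By \cite[Theorem 7.3]{CKL} it acts on the non-equivariant categories $\bigoplus_v D(\M(v,w))$, with $\Theta_i$ acting by $\otimes\det V_i$. The generators also act $\C^\times$-equivariantly, and then the relations hold up to grading shifts. So an element of $\hB$ acts on each $K^{\C^\times}(\M(v,w))$, up to a power of $q$.

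\subsection{Central charges}

Let $\fk=\g[t^{\pm1}]$, with the invariant form $(at^m,bt^n)=(a,b)\delta_{m+n,0}$. We allow the Cartan subalgebra $\h$ to be non-minimal, provided the form is nondegenerate. The algebra $\fk$ is graded by $\Lambda=Q\oplus\Z\delta$, where $t$ has degree $\delta$. A \emph{root} is a nonzero degree of $\fk$. It is real if $\la\gamma,\gamma\ra=2$ and imaginary otherwise. We write $\gamma^\vee\in\h$ for the vector dual to $\gamma$.

Let $M$ be the space of homomorphisms $Z=x+\sqrt{-1}\,y:\Lambda\to\C$ such that $Z(\delta)=1$, $y$ lies in the interior of the Tits cone, and $Z$ vanishes on no root. It contains the convex \emph{base chamber} $\sC=\{y(\alpha_i)>0\text{ for all }i\}$. The group $\widehat W=W\ltimes\Hom(Q,\Z)$ acts on $M$.

\begin{Lemma}\label{lem:pi1}
We have $\hB\cong\pi_1^{\mathrm{orb}}(M/\widehat W)$. Here $\Theta_i$ is the path in $\sC$ raising $x(\alpha_i)$ by $1$, and $T_i$ is the path from $\sC$ to $s_i\sC$ crossing $y(\alpha_i)=0$ where $0<x(\alpha_i)<1$. In particular, $\pi_1(M)$ is the kernel of $\hB\to\widehat W$.
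\end{Lemma}
\begin{proof}
This is van der Lek's presentation \cite{vdL}, for the coweight lattice. Stratify the universal cover $\widetilde M$ by the face of the Tits cone containing $y$. All strata have contractible components, so a presentation can be read off from codimensions at most two.

The open strata form one orbit, with stabilizer $\Hom(Q,\Z)$. For each $i$ there is one orbit in codimension one. The stabilizer of $\{y(\alpha_i)=0,\ 0<x(\alpha_i)<1\}$ is generated by the $\Theta_j$ with $j\neq i$ and by $s_i\Theta_i^{-1}$. This gives (2) and (3). For each pair $i,j$ there is one orbit in codimension two, since the alcoves in rank two are permuted transitively. This gives (1).
\end{proof}

\subsection{Main results}

\begin{Theorem}\label{thm:main}
Suppose $\sigma\in\hB$ preserves every $K^{\C^\times}(\M(v,w))$ and acts on each by a scalar. Then $\sigma=1$. In particular, the action of $\hB$ on $\bigoplus_{v,w}D(\M(v,w))$ is faithful.
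\end{Theorem}

\begin{Corollary}\label{cor:groups}
For every $\Gamma$ the following hold.
\begin{enumerate}
\item $\hB$ acts faithfully on $U_q(L\g)$.
\item $\hB$ has solvable word problem.
\item The pure subgroup $\pi_1(M)$ is residually torsion-free nilpotent, and hence bi-orderable.
\end{enumerate}
\end{Corollary}

Both are proved in section \ref{sec:proofs}.

\section{Stokes data}\label{sec:stokes}

\subsection{The local system}

For $Z\in M$ and $\theta\in\R$, let $\n_\theta$ be the sum of the root spaces $\fk_\gamma$ with $Z(\gamma)\in\R_{>0}e^{\pi\sqrt{-1}\theta}$. Let $N_\theta$ be the corresponding pro-unipotent group. A \emph{Stokes datum} is a family $(g_\theta\in N_\theta)_{\theta\in\R}$. Products of its factors are taken with $\theta$ increasing from left to right, and $g_J$ denotes the product over an interval $J$. Put
$$\sA_Z=\bigotimes_{\theta\in\R}\mathcal O(N_\theta).$$
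This is a polynomial ring in the \emph{variables} $s_v=(v,\log g_\theta)$, $v\in\fk_{-\gamma}$. Such a variable has \emph{weight} $\gamma$, \emph{phase} $\theta$ and \emph{mass} $|Z(\gamma)|$. Weights and masses add over monomials. The mass of a polynomial is the largest mass of its monomials. We write $\phi^+(f)$ for the largest phase occurring in $f$, and $f[2k]$ for $f$ with all phases raised by $2k$.

Polynomial identities can be checked on \emph{finite} data, meaning data with finitely many nonzero coordinates, all nilpotent. For these, every product $g_J$ makes sense.

Locally on $M$ there is a constant $C$ with
\begin{equation}\label{eq:support}
\|\gamma\|\le C|Z(\gamma)|\qquad\text{for all roots }\gamma.
\end{equation}
Indeed, only finitely many roots of $\g$ vanish at $y$, and all the others keep their sign on a fixed neighbourhood of $y$.

Fix $Z$ and $R$. If $Z'$ is close to $Z$, the roots of mass at most $R$ on one ray of $Z$ spread over nearby rays of $Z'$, and different rays do not mix. Modulo roots of larger mass, $N_\theta$ is the ordered product of the groups of these nearby rays. Substituting this product for $g_\theta$ \emph{transports} a polynomial from $\sA_Z$ to $\sA_{Z'}$. By (\ref{eq:support}) the logarithm of its mass is locally Lipschitz in $Z$, so only finitely many roots are needed along a compact path or homotopy. Thus the $\sA_Z$ form a local system $\sA$ on $M$, as in \cite{KS}. Transport does not change the total product $g_\R$ of a finite datum.

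The following generators are constant on $\sC$:
\begin{align*}
a^+_{i,r}&=\text{coefficient of }e_it^{-r}\text{ in }\log g_{(0,1)},\\
a^-_{i,r}&=\text{coefficient of }f_it^{-r}\text{ in }\log g_{(1,2)}.
\end{align*}
A \emph{real function} is a transport of some $a^\pm_{i,r}$ along a path.

\subsection{The bracket}

Let $F\in\mathcal O(N_\theta)$ have weight $\gamma$ and write $S=g_\theta$. Define its gradients $\xi^L,\xi^R\in\n_{\theta+1}$ by $(\xi^L,v)=dF(vS)$ and $(\xi^R,v)=dF(Sv)$ for $v\in\n_\theta$. Homogeneity of $F$ says that $\Ad_S^{-1}\xi^L-\xi^R+F\gamma^\vee\in\n_\theta$. We can therefore define a vector field $X_F$ on Stokes data as follows.
\begin{itemize}
\item $S$ varies by $\xi^LS-S\xi^R+\frac12F(\gamma^\vee S+S\gamma^\vee)$.
\item $g_{(\theta,\theta+1]}$ is multiplied on the left by $\xi^R$, and $g_{[\theta-1,\theta)}$ on the right by $-\xi^L$.
\item In addition, all factors to the right of $S$ are conjugated by $-\frac12F\gamma^\vee$, and all factors to the left by $\frac12F\gamma^\vee$.
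\end{itemize}
Set $\{F,F'\}=X_F(F')$ and extend by the Leibniz rule. If $F'$ has weight $\gamma'$ and phase $\theta'>\theta$, then
\begin{equation}\label{eq:bracket}
\{F,F'\}=-\{F',F\}=\big(\xi'^L,\Ad^{-1}_{g_{(\theta,\theta')}}\xi^R\big)-\tfrac12\la\gamma,\gamma'\ra FF',
\end{equation}
where the first term is omitted if $\theta'>\theta+1$. For two variables whose phases differ by less than $1$, the linear part of $\{s_v,s_{v'}\}$ is $\pm s_{[v,v']}$.

\begin{Lemma}
The bracket commutes with transport.
\end{Lemma}
\begin{proof}
Suppose a ray splits, so that its factor is $S=S_<S_\theta S_>$. By the Leibniz rule we may assume that $F$ depends only on $S_\theta$. Write $\Ad_{S_>}^{-1}\xi^R=v+\xi$, with $v$ tangent to the group of $S_>$ and $\xi$ on the ray opposite to the unsplit one. We have $dF(Su)=(\xi^R,\Ad_{S_>}u)$, so $\xi$ is the right gradient of $F$ on the unsplit ray.

The identity $\xi^RS_>=S_>v+S_>\xi$ now shows that the two definitions of $X_F$ agree to the right of $S$. Similarly they agree to the left. They then agree on $S$, because both change $g_\R$ by $\frac12F(\gamma^\vee g_\R+g_\R\gamma^\vee)$.
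\end{proof}

\begin{Lemma}\label{lem:finite}
If $f$ is real and $u\in\sA_Z$, then $\prod_k(X_f-c_kf)\,u=0$ for finitely many constants $c_k$.
\end{Lemma}
\begin{proof}
The claim is invariant under transport. So we may move to the wall $y(\alpha_i)=0$, where $f$ is the coefficient of a simple root $\alpha$ in a unipotent subgroup of affine $\mathrm{SL}_2$. Then $X_f=D+fE$.

The derivation $E$ multiplies a variable of weight $\gamma$ by $\mp\frac12\la\alpha,\gamma\ra$, according as it lies to the right or left of $f$. The derivation $D$ is given by $\pm\ad e_{-\alpha}$ on the two adjacent half-planes and by translation on the opposite rays. Both kill $f$. On each side of $f$, the derivation $D$ is homogeneous for $E$, and it is locally nilpotent because $\ad e_{-\alpha}$ is. So $X_f$ is locally triangular over $\C[f]$, with diagonal entries in $\C f$.
\end{proof}

\section{Leading terms}\label{sec:leading}

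Call $\Gamma$ \emph{large} if it is connected and its Cartan matrix is indefinite and nondegenerate. In sections \ref{sec:leading} and \ref{sec:connected} we assume that $\Gamma$ is large.

A \emph{gauge} is a positively homogeneous, locally convex function $\chi$ on the universal cover of $\C^\times$. It is \emph{strict} if it is linear on no sector. The charge and phase of a variable determine a point of this cover, so $\chi$ defines a degree $\deg_\chi$ on $\sA_Z$. Mass is the degree for a strict gauge. Under transport, $\deg_\chi f$ is continuous in $Z$. Call $Z$ \emph{generic} if non-proportional roots have non-parallel charges.

\begin{Proposition}\label{prop:leading}
Let $f$ be real and $Z$ generic. There is one monomial of $f$ which has strictly larger degree than all the others for every strict gauge. It involves only variables whose weights are real roots.
\end{Proposition}
\begin{proof}
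Let $\chi$ be strict and let $h$ be the top degree part of $f$. Without changing $\chi$ on the rays used by $f$, make it linear on a small \emph{zone} around each of them and strict elsewhere.

By convexity, the first term of (\ref{eq:bracket}) has degree less than $\deg_\chi FF'$ unless $\chi$ is linear on $[\theta,\theta']$. So the bracket respects the degree filtration. In the associated graded bracket, that term survives only inside a zone. Write $\bar X$ for the graded version of $X_h$. By Lemma \ref{lem:finite}, every variable $s$ satisfies a relation
\begin{equation}\label{eq:symbol}
\textstyle\prod_k(\bar X-c_kh)\,s=0.
\end{equation}

\emph{Step 1: $h$ involves no imaginary ray.} Suppose it involves one, of phase $\theta$. Let $\xi\in\fk_{-\gamma}$ be the component of largest mass in the right gradient of $h$ at $\theta$. Its coefficients lie in the fraction field $L$ of the variables on the rays of $f$.

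Let $\mathfrak a$ be the ideal generated by the variables in the zone of $\theta$ with phase greater than $\theta$. Then $\bar X$ preserves $L$ and $\mathfrak a$. Modulo $\mathfrak a^2$, it sends $s_v$ to $-s_{[\xi,v]}$ plus terms in which the weight of the variable has been raised by less than $\gamma$. So (\ref{eq:symbol}) forces $\ad\xi$ to be nilpotent on each such $v$. It is then nilpotent on $\fk_{-\beta}$ for every root $\beta$ of phase in $(\theta,\theta+1)$, since $\beta+k\gamma$ eventually lies in the zone.

If $\gamma\in\Z\delta$ this is false, because the roots separate $\h$. Otherwise $W\gamma$ is infinite, so we can choose a real root $\beta$ with $\la\beta,\gamma\ra\ll0$. Adding a multiple of $\delta$ puts its phase in $(\theta,\theta+1)$. Take $\xi'\in\fk_\gamma$ with $[\xi',\xi]=\gamma^\vee$. It kills $v=e_{-\beta}$, since $\gamma-\beta$ has norm greater than $2$. Hence
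$$(\ad\xi')(\ad\xi)^kv=-\Big(k\la\beta,\gamma\ra+\tbinom k2\la\gamma,\gamma\ra\Big)(\ad\xi)^{k-1}v.$$
The coefficient is never zero, which is a contradiction.

\emph{Step 2: $h$ is a monomial.} If not, perturb $\chi$ so that the exponents of $h$ lie on an edge. Then $h=m\,p(z)$, where $m$ is a monomial, $z$ is a Laurent monomial of weight zero, and $p$ has a root $z_0\ne0$ of some multiplicity $e$. Put $\partial=h^{-1}\bar X$. For a variable $s$ outside the zones,
$$\partial z=\lambda z,\qquad \partial s=s\big(\lambda_0+\lambda_1zp'/p\big)$$
with rational constants $\lambda,\lambda_0,\lambda_1$.

Choose the phase of $s$ between the two lowest phases occurring in $z$. Then $\lambda_1$ is a fixed nonzero multiple of $\la\alpha,\beta\ra$, where $\alpha$ is the real root at the lowest phase and $\beta$ is the weight of $s$. The positive imaginary roots of $\g$ span $Q_\R$ and are stable under $W$ and under positive multiples. So we can give $\la\alpha,\beta\ra$ either sign while keeping the phase in this interval. Arrange that $\lambda_1\ne0$ and $\lambda\lambda_1\le0$.

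Now $s^{-1}\partial^ks$ has a pole of order exactly $k$ at $z_0$, with leading coefficient $z_0^k\prod_{j<k}(e\lambda_1-j\lambda)$. Since $\partial h=0$, this contradicts (\ref{eq:symbol}).

Finally, the strict gauges form a convex set, so the monomial $h$ is independent of $\chi$.
\end{proof}

\begin{Corollary}\label{cor:type}
Let $f$ be a product of real functions. At each $Z\in\widetilde M$ there are weights $\gamma_\theta\in\Lambda$, almost all zero, with $Z(\gamma_\theta)$ on the ray of phase $\theta$, such that
$$\deg_\chi f=\sum_\theta\chi(Z(\gamma_\theta))$$
for every gauge $\chi$. The sum of the $\gamma_\theta$ over an interval is locally constant in $Z$ as long as they vanish at its endpoints.
\end{Corollary}
\begin{proof}
For generic $Z$, take the weights of the leading monomial. Every compactly supported smooth function of the phase is a difference of gauges. So if $f$ has no variables at the endpoints of $J$, the function $\sum_{\theta\in J}Z(\gamma_\theta)$ extends continuously to non-generic $Z$.

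Locally it agrees at each point with one of finitely many complex affine functions. Two of these coincide only in complex codimension one, so it is a single one of them. This defines the $\gamma_\theta$ everywhere.
\end{proof}

\section{The connectedness theorem}\label{sec:connected}

Fix a product $f$ of real functions, viewed as a section of $\sA$ over $\widetilde M$.

\subsection{The outer complex}

Let $\rho(\alpha_i)=1$ for all $i$. Let $P$ be the set of dominant vectors of the form $\rho-\la\beta,\cdot\ra$ with $\beta\in\sum_i\R_{\ge0}\alpha_i$. It is a pointed rational polyhedron which meets every wall.

Let $p\in P$ and $J=\{j:p(\alpha_j)=0\}$. Then $\la\beta,\alpha_j\ra=1$ for $j\in J$, so $J$ is of finite type and lies in the support of $\beta$. It follows that near $p$, the set $W_JP$ is the product of the span of the coroots of $J$ with a convex cone.

A \emph{chamber} is a component of the preimage in $\widetilde M$ of an open Weyl chamber under $y$. Take one copy of $P$ for each chamber. Glue two copies along the face through $p$ if their chambers meet the same component of the preimage of the tube $\{y\text{ near }p\}$. This gives a connected polyhedral complex $\sD$, the \emph{outer complex}. We also write $p$ for the value of $y$ at a point $p\in\sD$.

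Let $\sD_n$ be the union of the cells on whose chambers $\phi^+(f)<n$. On $\sD_n$ put
$$d_n=\sum_{n-1<\theta<n}|y(\gamma_\theta)|.$$
This is the degree of $f$ for the gauge equal to $|\mathrm{Im}|$ on $(n-1,n)$ and zero elsewhere. By Corollary \ref{cor:type} it is linear on each cell, with integer coefficients. Its continuity will follow from Lemma \ref{lem:local}(1).

\begin{Theorem}\label{thm:connected}
Every nonempty set $\{p\in\sD_n:d_n(p)\le c\}$ is connected.
\end{Theorem}

The rest of this section proves the theorem. In formulas we take $n=1$. Other values of $n$ are obtained by shifting the phases, and replacing $Z$ by $-Z$ if $n$ is even.

\subsection{The inner complex}

Fix $p\in\sD_1$. Call a root \emph{light} if it vanishes at $p$, and \emph{heavy} otherwise. The light roots are those of $\fl[t^{\pm1}]$, for a Levi subalgebra $\fl$ of finite type.

A \emph{sheet} is a component of $\{y=p\}$ in the universal cover of the tube around $p$. It lies over an alcove of $\fl$ in the space of $x$. Let $\sE$ be the Deligne complex of the affine Artin group of $\fl$. It has one closed alcove for each sheet, and we call it the \emph{inner complex}. Fixing $x$ in a sheet $A$ and moving $y$ near $p$ sweeps out the \emph{apartment} of $A$ in $\sD$.

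Call a sheet \emph{admissible} if $\phi^+(f)<1$ on it. Let $\sK$ be the set of admissible sheets and $\sE_1\subset\sE$ the union of their alcoves. We will use two kinds of paths.
\begin{itemize}
\item[($*$)] The shear $x\mapsto x+ry$ preserves the order of the rays. As $r\to\infty$, it moves each non-integer phase down towards an integer.
\item[($**$)] If $x$ is fixed and generic while $y$ moves, no ray crosses the imaginary axis.
\end{itemize}
Applying ($*$) and then ($**$), we see that a neighbourhood of $p$ in $\sD_1$ is the union of the apartments of the admissible sheets.

On a sheet $A$ the light factors have integer phases. Write $N_A=N_0$, $g=g_0$ and $m=g_{(0,1)}$. If $A$ is admissible, then $f$ is a function of $g$, $m$ and the variables of negative phase.

The walls of $A$ are the simple roots of $N_A$. To cross the wall $\beta$ \emph{forwards}, go around $Z(\beta)=0$ so that the phases of $\pm\beta$ drop by one. Put $\alpha=-\beta$, and write $g_0=u_\beta g'$ and $g_1=u_\alpha g''$ with $u_\beta,u_\alpha$ in the root subgroups. On the new sheet,
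\begin{equation}\label{eq:cross}
g^{\mathrm{new}}=g'u_\alpha,\qquad m^{\mathrm{new}}=u_\alpha^{-1}mu_\alpha.
\end{equation}
So forward crossings preserve admissibility. The alcoves reached from $A$ by reduced forward galleries form an affine space, the \emph{flat} of $A$.

On $\sE_1$ put
$$d^p=\sum_{0\le\theta<1}x(\gamma_\theta).$$
By Corollary \ref{cor:type} it is affine on each alcove, with integer coefficients.

Let $h$ be the part of $f$ of highest $p$-degree in $m$. Regard it as a family of functions of $(g,m)$, with the variables of negative phase as parameters. Let $\sU_A$ be the smallest $\Lambda$-graded space which contains these functions and is stable under left translation of $g$. It is finite-dimensional, and a root vector $e_\gamma$ lowers its weights by $\gamma$. For a linear form $\ell$ on $\Lambda$, let
$$G_A(\ell)=\max\{\ell(\nu):\nu\text{ a weight of }\sU_A\},$$
and let $\sU_A^\ell$ be the sum of the weight spaces where the maximum is attained.

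\begin{Lemma}\label{lem:local}
Let $A\in\sK$.
\begin{enumerate}
\item On the apartment of $A$ we have $d_1(p+z)=d_1(p)+G_A(z)$. On the flat of $A$ we have $d^p(x)=G_A(x)$.
\item If $d^p$ is not affine across the wall of $\gamma$ at a generic point $x$ of that wall in the flat, then $e_\gamma$ acts nontrivially on $\sU_A^x$.
\item The reduced backward gallery from $A$ with inversion subgroup $N_w\subset N_A$ ends in $\sK$ if and only if $f(gu,u^{-1}mu)=f(g,m)$ for all $u\in N_w$.
\item Suppose crossing the wall $\alpha$ backwards gives $A'\in\sK$. The apartments of $A$ and $A'$ agree where $\ell(\alpha)\ge0$, and so do their flats. For such $\ell$,
$$G_A(\ell)\le G_A(s_\alpha\ell).$$
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) Factor $g=g^-g^+$, where $g^+$ collects the roots on which $\ell>0$. When we move to $y=p+\ell$, or to the alcove of $x=\ell$, the factor $g^+$ is counted together with $m$ and the factor $g^-$ is not. The factors entering from phase $1$ do not occur in $f$. So the required value is the largest $\ell$-weight of $h$ as a function of $(g^+,m)$. For $d^p$ this uses the gauge given by $y+\epsilon x$ on one half-plane, for small $\epsilon>0$. The largest weight equals $G_A(\ell)$, since neither the variables of $g^-$ nor left translation of $g^+$ can increase it.

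(2) By Corollary \ref{cor:type}, the gradient of $d^p$ changes only if some nonzero $\gamma_\theta$ enters or leaves $[0,1)$ during the crossing. None enters from above. So the leading monomial of $f$, which is a monomial of $h$, contains the variable of weight $\gamma$ that leaves at the left end of $g$.

(3) This follows by iterating (\ref{eq:cross}) backwards.

(4) The path from $A'$ to $A$ runs through $y(\alpha)>0$, which gives the gluing. By (3), an element of $\sU_A$ is determined by its values on pairs $(g',m)$, where $g'$ is as in (\ref{eq:cross}). On these pairs, left translation by $u_\alpha$ becomes conjugation, which extends to an integrable action of $\mathfrak{sl}_2$. So if $\nu$ is a weight with $\la\nu,\alpha\ra>0$, then $s_\alpha\nu$ is also a weight. If instead $\la\nu,\alpha\ra\le0$, then $s_\alpha\ell(\nu)\ge\ell(\nu)$.
\end{proof}

\subsection{Local cones}

Near $p$, the complex $\sD_1$ is the product of a convex cone with one \emph{outer cone} for each simple factor of $\fl$. Near a point $x_0$, the complex $\sE_1$ is the product of a vector space with one \emph{inner cone} for each irreducible factor of the finite root system vanishing at $x_0$.

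Admissibility is a separate condition on each factor. Indeed, by (\ref{eq:cross}), crossings for one factor neither change nor involve the light variables of another. Since $d_1$ and $d^p$ are affine on cells, they are sums of functions on the factors.

Thus each cone carries a homogeneous function $\varphi$. It is a union of vector spaces, which we again call apartments, indexed by its admissible sheets $A$. On the apartment of $A$ the function is convex. It is the support function $\varphi_A$ of the weights of $\sU_A^{\mathrm{top}}$, where $\sU_A^{\mathrm{top}}=\sU_A$ for an outer cone and $\sU_A^{\mathrm{top}}=\sU_A^{x_0}$ for an inner cone.

\begin{Proposition}\label{prop:cone}
Every inner or outer cone has the following properties.
\begin{enumerate}
\item[(a)] The set $\{\varphi<0\}$ is connected or empty.
\item[(b)] If $\varphi$ has a local minimum, then $\varphi\ge0$ everywhere.
\end{enumerate}
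\end{Proposition}

We first record what this implies.

\begin{Lemma}\label{lem:morse}
Let $d$ be $d_n$ or $d^p$, and suppose its cones satisfy (a) and (b). Then on each component of its domain, the sublevel sets of $d$ are connected and every local minimum is global.
\end{Lemma}
\begin{proof}
Both properties pass to products. For (a), any negative point can be joined to a negative point in a single factor, and two such points in different factors are joined by a segment. By (b), the local minima of value $c$ are open and closed in $\{d\le c\}$.

Take a piecewise linear path in $\{d\le c\}$ between two points of $\{d<c\}$. It avoids these local minima. So each of its segments at level $c$ lies in a cell where $d$ takes smaller values, and we push it into that cell. By (a), the pieces can be joined inside $\{d<c\}$.

Each break point can then be moved to a vertex without increasing $d$. The values of $d$ at vertices form a discrete set, so repeating this proves connectedness. The last claim follows.
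\end{proof}

\begin{Lemma}\label{lem:inner}
Suppose the inner cones satisfy (a) and (b). Then $\sK$ is connected by galleries, and every local minimum of $d^p$ is global. The same holds for each simple factor of $\fl$ separately.
\end{Lemma}
\begin{proof}
Define $\sE_n$ and $d^p_n$ for all $n$ as we did for $n=1$. If $f$ has no heavy variables of phase in $(n-1,n)$, then
\begin{equation}\label{eq:zero}
d^p_n\ge0\quad\text{and}\quad\{d^p_n=0\}=\sE_{n-1}.
\end{equation}
Indeed, $d^p_n(x)=0$ means that the variables of phase $n-1$ belong to the finite root system vanishing at $x$. The forward gallery of its longest element removes them.

This applies to all $n>1$. By Lemma \ref{lem:morse}, each inclusion $\sE_{n-1}\subset\sE_n$ is then injective on $\pi_0$. The union $\sE$ is connected, so $\sE_1$ is connected. Two admissible alcoves through one point are joined by a gallery in $\sK$, because two elements of a spherical Artin group have a common positive multiple.
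\end{proof}

\subsection{Proof of Proposition \ref{prop:cone}}

We treat the two kinds of cone together. Lemma \ref{lem:inner} is used only for outer cones, so the argument is not circular.

Let $\sK$ now denote the admissible sheets of the given cone. This set is connected by galleries. For an inner cone this follows from the existence of common multiples, and for an outer cone from Lemma \ref{lem:inner}. Let $\sK^-$ be the set of $A\in\sK$ for which $\varphi_A$ takes a negative value. We may assume that $\sK^-\neq\emptyset$.

\emph{Step 1: folding.} Let $A\in\sK^-$ and let $A'\in\sK$ be a backward neighbour. By Lemma \ref{lem:local}(4), $\varphi_A$ is negative somewhere on the half-space shared with $A'$. So $A'\in\sK^-$, and the convex sets $\{\varphi_A<0\}$ and $\{\varphi_{A'}<0\}$ meet. To prove (a) it suffices to show that $\sK^-$ is connected.

Let $\Omega_A$ be the set of $w$ whose reduced backward gallery from $A$ ends in $\sK$.

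\emph{Step 2: if $A\notin\sK^-$ then $\Omega_A$ is finite.} This is clear for an inner cone. Consider an outer cone, with simple factor $\fl_0$, and suppose $\Omega_A$ is infinite.

Take a limiting direction of its alcoves. This gives a nonzero coweight $\eta$ such that $f$ is invariant, in the sense of Lemma \ref{lem:local}(3), under the whole subgroup of $N_A$ on whose roots $\eta>0$. Let $\Phi$ be the set of roots of $\fl_0$ on which $\eta>0$. We may take $\eta=\sum_{\alpha\in\Phi}\alpha^\vee$.

Invariance gives $h(g^-g^+,m)=h(g^-,g^+m(g^+)^{-1})$. So $\varphi_A(\eta)$ is the largest $\eta$-weight of a homogeneous coefficient $F(m)$ of $h$. For $\alpha\in\Phi$ and $k\gg0$, the function $h$ is unchanged when $g$ is multiplied by $\exp(e_\alpha t^k)$. Hence $F$ is killed by $e_\alpha t^k$, and its weight $\nu$ satisfies $\la\nu,\alpha\ra\le0$.

Since $\varphi_A(\eta)\ge0$, some nonzero $F$ has $\la\nu,\alpha\ra=0$ for all $\alpha\in\Phi$. It is invariant under all the corresponding copies of $\mathfrak{sl}_2$, and these generate $\fl_0[t^{\pm1}]$.

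The lowest order part of $F$ is then an invariant polynomial on $V[t^{\pm1}]$, where $V$ is a finite-dimensional $\fl_0$-module. Applying $at^k$ with $a\in\fl_0$ and $k\gg0$ shows that it depends only on $V^{\fl_0}[t^{\pm1}]$. So $h$ does not vanish on the locus where $m$ commutes with $\fl_0$. The crossings (\ref{eq:cross}) do not change such $m$. Hence every $\sU_B$ has a weight orthogonal to the roots of $\fl_0$. This gives $\varphi\ge0$, contrary to $\sK^-\ne\emptyset$.

\emph{Step 3: proof of (a).} We use Takahashi's method for proving confluence. Write $A\Rightarrow B$ if $B\in\sK$ is reached from $A$ by a reduced backward gallery.

Suppose $ws,wt\in\Omega_A$ are both longer than $w$. By Lemma \ref{lem:local}(3) the whole coset $wW_{s,t}$ lies in $\Omega_A$, since two simple root vectors generate the nilpotent algebra in rank two. So a finite $\Omega_A$ has a greatest element. For $A\notin\sK^-$, let $A^*$ be the corresponding sheet. Then $A\Rightarrow B$ implies $B\Rightarrow A^*$.

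Label each $A\in\sK$ by the component of $\sK^-$ first reached by the sequence $A,A^*,A^{**},\dots$, or by $\emptyset$ if there is none. If $A\Rightarrow B$, then
$$A\Rightarrow B\Rightarrow A^*\Rightarrow B^*\Rightarrow\cdots$$
as long as the terms are defined. By Step 1, $A$ and $B$ have the same label. So the label is constant on $\sK$. This proves (a). It also shows that every admissible sheet has a backward gallery to $\sK^-$.

\emph{Step 4: proof of (b).} We use induction on the rank. By homogeneity, a local minimum has value zero. The cones at a nonzero point have smaller rank. So being a local minimum propagates along any segment in $\{\varphi=0\}$ which avoids the origin.

Suppose the apartment of $A$ contains a local minimum $z\ne0$. By convexity $\varphi_A\ge0$. We claim that the apartment of any admissible backward neighbour $A'$ also contains a nonzero local minimum. By Step 3 this is a contradiction.

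Let $\alpha$ be the wall crossed. If $z(\alpha)\ge0$ there is nothing to prove. Otherwise Lemma \ref{lem:local}(4) shows that $\varphi_A$ vanishes on the segment $[z,s_\alpha z]$. We can replace $z$ by $s_\alpha z$, unless this segment passes through the origin.

In that remaining case $\varphi_A(\pm\alpha^\vee)=0$, so all weights of $\sU_A^{\mathrm{top}}$ are orthogonal to $\alpha$. Let $T$ be the set of walls of $A$ in the given factor which are orthogonal to $\alpha$. It is of finite type. The other simple root vectors of the factor kill $\sU_A^{\mathrm{top}}$, because they would produce weights not orthogonal to $\alpha$. By (\ref{eq:cross}) they also kill $\sU_B^{\mathrm{top}}$, for every admissible $B$ reached from $A$ across walls in $T$.

The apartment of each such $B$ contains $z$, so $\varphi_B\ge0$. Choose $x_1$ on the face of the alcove $A$ where exactly the walls $T$ vanish, close to $x_0$ for an inner cone. By Lemma \ref{lem:local}(2), $d^p$ bends only along hyperplanes through $x_1$. This holds on the whole flat of $B$ for an outer cone, and near $x_0$ for an inner cone. So the slopes of $d^p$ at $x_1$ are given by the $\varphi_B$, and $x_1$ is a local minimum of $d^p$.

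For an inner cone, $x_1-x_0$ is a local minimum on which $\alpha>0$, and the claim follows. For an outer cone, $d^p$ is bounded below on this factor by Lemma \ref{lem:inner}. But by Lemma \ref{lem:local}(1) it is unbounded below on the flat of any sheet in $\sK^-$. So this case does not occur. \qed

\subsection{Proof of Theorem \ref{thm:connected}}

By Lemma \ref{lem:morse} it suffices to show that each $\sD_n$ is connected. Their union is connected, so we need the inclusions $\sD_{n-1}\subset\sD_n$ to be injective on $\pi_0$. The same lemma gives this for $\{d_n=0\}\subset\sD_n$. It remains to show that the subcomplex $\sD_0$ is open in $\{d_1=0\}$.

Let $p'$ be near $p$, with $d_1(p)=d_1(p')=0$ and $p'\notin\sD_0$. By (\ref{eq:zero}), $d^{p'}$ has a positive minimum, say at $x_0$. Shear $x_0$ far in the direction $p'$, and perturb it generically in the directions on which the roots light at $p'$ vanish. This does not change $d^{p'}$.

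The heavy rays used by $f$ at $x_0$ are the same for all sheets through $x_0$. By ($*$), none of them now has phase in $[-\frac12,0)$. Move $y$ along the segment from $p'$ to $p$. By ($**$), no further variable of $f$ arrives at phase $0$. So the sheets through $x_0$, their admissibility and the inner function are the same for $p$ as for $p'$.

Thus $d^p$ has a positive local minimum. It is global by Lemma \ref{lem:inner}, so $p\notin\sD_0$. \qed

\section{Faithfulness on Stokes data}\label{sec:faithful}

Let $\Gamma$ be arbitrary again. It is a full subgraph of a large graph $\Gamma^+$. To see this, first make it connected and indefinite, with Cartan matrix $C$. Then attach a leaf to each vertex. The determinant becomes $\det(2C-1)$, which is odd.

A loop $\sigma$ in $M$ lifts to the space $M^+$ of $\Gamma^+$, by giving the new simple roots constant charges with large imaginary part. Along the lift, no root outside the lattice of $\Gamma$ reaches the real axis. So transport preserves the degree in the new simple roots on each interval $(n-1,n)$. In particular, it agrees with the transport for $\Gamma$ on the variables of $\Gamma$. Hence Proposition \ref{prop:leading} applies to $\sigma(a^\pm_{i,r})$ for every graph.

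\begin{Theorem}\label{thm:stokes}
If $\sigma\in\pi_1(M)$ fixes all the $a^\pm_{i,r}$, then $\sigma=1$. If $\Gamma$ is large, it is enough that $\sigma$ fixes the $a^+_{i,0}$.
\end{Theorem}
\begin{proof}
Suppose $\Gamma$ is large. Choose $\gamma=\sum n_i\alpha_i$ with $n_i>0$ and $\la\gamma,\alpha_i\ra<0$ for all $i$. Put $f=\prod_i(a^+_{i,0})^{n_i}$. On the cell of $\sC$ we have $d_1=\rho(\gamma)-\la\beta,\gamma\ra$. This has a strict minimum at $\beta=0$, a point which belongs to no other cell.

By Theorem \ref{thm:connected}, the sublevel set at this value is a single point. The deck transformation $\sigma$ preserves $d_1$, so it fixes the chamber $\sC$. As $\sC$ is convex, $\sigma=1$.

In general, restriction $M^+\to M$ sends the lift of $\sigma$ to $\sigma$. So it suffices to show that the lift fixes $a^+_{j,0}$ for each new vertex $j$.

Let $\mathfrak z$ be the centre of the Levi subalgebra of $\Gamma$. The loop fixes all iterated brackets of the $a^\pm_{i,r}[2k]$ with $i\in I$. Their linear parts span the linear functions on the Stokes data of $\Gamma$ modulo $\mathfrak z[t^{\pm1}]$. So $\sigma$ fixes every finite datum of $\Gamma$, up to central factors.

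Insert an infinitesimal factor of degree $\alpha_j$ into $g_{(0,1)}$. Since $g_\R$ is preserved, this factor is changed only by conjugation by $\exp\mathfrak z[t^{\pm1}]$. Thus $\sigma$ multiplies the series $\sum_ra^+_{j,r}t^{-r}$ by an element of $\sA[t^{\pm1}]$. The same is true of $\sigma^{-1}$, so this element is a unit. It equals $1$ on the trivial datum, and hence everywhere.
\end{proof}

\section{The classical limit}\label{sec:limit}

\subsection{The quantum loop algebra}

Let $E_{i,r},F_{i,r},h_{i,k},K_i$ be the Drinfeld generators of $U_q(L\g)$. Multiply the first three by $q-q^{-1}$ and call the results $X^+_{i,r},X^-_{i,r},P_{i,k}$. Put $\{u,v\}=[u,v]/(q-q^{-1})$.

Below, $\doteq$ denotes an identity whose coefficients are regular at $q=1$, and we display only their values there. The $K_i$ and $P_{i,k}$ commute, and
\begin{equation}\label{eq:drinfeld}
\begin{gathered}
\{K_j,X^\pm_{i,r}\}\doteq\pm\tfrac12c_{ij}X^\pm_{i,r}K_j,\qquad
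\{P_{j,k},X^\pm_{i,r}\}\doteq\pm c_{ij}X^\pm_{i,r+k},\\
\{X^+_{i,r},X^-_{j,s}\}=\delta_{ij}\big(K_i\Psi^+_{i,r+s}-K_i^{-1}\Psi^-_{i,r+s}\big),
\end{gathered}
\end{equation}
where $\sum_r\Psi^\pm_{i,r}u^r=\exp(\pm\sum_{k>0}P_{i,\pm k}u^{\pm k})$.

By \cite{Nak}, this algebra acts integrably on $\bigoplus_vK^{\C^\times}(\M(v,w))\otimes\C(q)$. The class of the point $\M(0,w)$ is a highest weight vector. On it $K_i=q^{w_i}$, and $P_{i,k}$ is $w_i$ times a function of $q$ independent of $w$.

By \cite[Theorem 2.5 and Proposition 3.3]{CKL}, $T_i$ acts as one of Lusztig's symmetries. Up to scalars on weight spaces, these are $T'_{i,-1}$ and its inverse \cite{Lu}. Such scalars do not affect Theorem \ref{thm:main}, and neither does the automorphism of $\hB$ which inverts all the generators. So we take $T_i=T'_{i,-1}$.

By \cite{Lu,Be}, conjugation by $T_i$ acts on the $K_j$ by the reflection $s_i$ and fixes $X^\pm_{j,r}$ if $c_{ij}=0$. Moreover,
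\begin{equation}\label{eq:T}
\begin{gathered}
X^\pm_{i,0}\mapsto-K_i^{\mp1}X^\mp_{i,0},\qquad X^\pm_{i,\mp1}\mapsto-K_i^{\pm1}X^\mp_{i,\mp1},\\
X^\pm_{j,r}\mapsto\mp\big(\{X^\pm_{i,0},X^\pm_{j,r}\}-\tfrac12X^\pm_{i,0}X^\pm_{j,r}\big)\quad\text{if }c_{ij}=-1,
\end{gathered}
\end{equation}
again in the sense of $\doteq$. Conjugation by $\Theta_i$, suitably normalized, sends $X^\pm_{i,r}$ to $X^\pm_{i,r\pm1}$ and fixes the other generators.

The direction of this shift is forced by relation (3). Indeed, suppose (3) held projectively for both directions. Then $T_i^2$ would be conjugate to a multiple of $T_i^{-2}$ on the K-theory of $T^*\mathbb G(2,4)$. But its eigenvalues there are proportional to $1,q^{4},q^{12}$ or to their inverses.

\subsection{Periodic Stokes data}

Consider Stokes data with $g_{\theta+2}=\kappa g_\theta\kappa^{-1}$, where $\kappa$ is an element of the torus, and put $K_i=\kappa^{\alpha_i/2}$. Their coordinate ring $\per$ is the quotient of $\sA[K_i^{\pm1}]$ by the relations $F[2]=\kappa^\gamma F$, for $F$ of weight $\gamma$. It is a polynomial ring over $\C[K_i^{\pm1}]$ in the variables of phase in $[0,2)$.

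Define a bracket on $\per$ by
$$\{F,F'\}=\sum_{|k|\le N}\kappa^{-k\gamma'}X_F(F'[2k])\quad(N\gg0),\qquad\{\kappa^\gamma,F'\}=\la\gamma,\gamma'\ra\kappa^\gamma F'.$$
It is well defined by (\ref{eq:bracket}), and it commutes with transport.

In terms of $L=g_{[0,2)}\kappa$, the vector field of $F$ is conjugation by
$$(\pi^-+\tfrac12\pi^0)\nabla^LF+(\pi^++\tfrac12\pi^0)\nabla^RF.$$
Here $\pi^+,\pi^-,\pi^0$ are the projections to $\n_{[0,1)},\n_{[1,2)},\h$, and $\nabla^L,\nabla^R$ are the left and right gradients in $L$. Indeed, the insertions defining $X_F$ cancel in $L$, except for the parts which cross phase $0$ or $2$. So this is the Semenov-Tian-Shansky bracket \cite{STS}, and it satisfies the Jacobi identity.

Over $\sC$ put $X^+_{i,r}=a^+_{i,r}$ and $X^-_{i,r}=K_ia^-_{i,r}$. Let $P_{i,k}$ be the value of $\alpha_i$ on the coefficient of $t^{-k}$ in $\log g_1$ (for $k>0$) or in $\log g_0$ (for $k<0$).

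Let $T_i$ and $\Theta_i$ act on $\per$ by an automorphism of $\fk$, followed by transport back along their paths. For $\Theta_i$ the automorphism is $e_i\mapsto e_it^{-1}$, $f_i\mapsto f_it$. For $T_i$ it is
$$e_i\mapsto-f_i,\quad f_i\mapsto-e_i,\quad e_j\mapsto[e_j,e_i],\quad f_j\mapsto[f_i,f_j]\qquad(c_{ij}=-1),$$
with the remaining generators fixed.

\begin{Lemma}\label{lem:match}
The formulas (\ref{eq:drinfeld}) and (\ref{eq:T}), and the formula for $\Theta_i$, hold in $\per$.
\end{Lemma}
\begin{proof}
The gradient of $a^+_{i,r}$ is $\xi=f_it^r$. Carrying $\xi$ to phase $1$ or to phase $0$ produces the Cartan terms $-a^+_{i,r+k}\alpha_i^\vee t^{-k}$. This gives the bracket with $P_{j,k}$. The case of $a^-_{i,r}$ is symmetric.

Carrying $\xi$ further, through $g_1$ or $g_0$, multiplies it by the series $\Psi^+_i$ or $\Psi^-_i$. Hence
$$\{a^+_{i,r},a^-_{j,s}\}=\delta_{ij}\big(\Psi^+_{i,r+s}-K_i^{-2}\Psi^-_{i,r+s}\big)+\tfrac12c_{ij}a^+_{i,r}a^-_{j,s}.$$
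The factor $K_j$ in $X^-_{j,s}$ cancels the last term. This proves (\ref{eq:drinfeld}).

On the wall crossed by $T_i$, the simple roots of $N_0$ are $\alpha_i$ and $\delta-\alpha_i$. Their coefficients and those of their negatives are constant across the wall. Therefore $T_i$ sends
$$a^+_{i,0},\ a^-_{i,0},\ a^+_{i,-1},\ a^-_{i,1}\qquad\text{to}\qquad-a^-_{i,0},\ -a^+_{i,0}[2],\ -a^-_{i,-1}[-2],\ -a^+_{i,1}.$$
This is the first line of (\ref{eq:T}).

On the same wall, $T_i(a^+_{j,r})$ is the coefficient of $[e_j,e_i]t^{-r}$ in $\log g_{(0,1)}$. The vector field of $a^+_{i,0}$ acts on $g_{(0,1)}$ by $\ad(f_i-\frac12a^+_{i,0}\alpha_i^\vee)$. So
$$\{a^+_{i,0},a^+_{j,r}\}=-T_i(a^+_{j,r})+\tfrac12a^+_{i,0}a^+_{j,r}.$$
The computation for $a^-_{j,r}$ uses $\ad e_i$ in the same way. The formula for $\Theta_i$ is immediate.
\end{proof}

\subsection{From K-theory to Stokes data}

An \emph{expression} is built from $X^\pm_{i,r},P_{i,k},K_i^{\pm1}$ using sums, products, brackets and scalars regular at $q=1$. It has a quantum value in $U_q(L\g)$ and a classical value in $\per$. Let $\mathfrak c\subset\per$ be the ideal of the locus where the coefficients of $\log g_0$ and $\log g_1$ lie in the span of the coroots. It is generated by Poisson central variables.

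\begin{Proposition}\label{prop:limit}
If the quantum value of an expression acts by zero on the K-theory of all quiver varieties, then its classical value lies in $\mathfrak c$.
\end{Proposition}
\begin{proof}
We first rewrite the expression, using only (\ref{eq:drinfeld}), the Leibniz and Jacobi identities, and $uv=vu+(q-q^{-1})\{u,v\}$. These rules hold on both sides.

They turn it into a polynomial in $K_i^{\pm1}$, $P_{i,k}$ and Lie words in the $X$'s. A Lie word containing both signs reduces to terms with fewer $X$'s. By induction on the number of $X$'s we reach a sum of terms $u^-u^0u^+$. Here $u^\pm$ is a product of Lie words in the $X^\pm$, and $u^0$ is a polynomial in the $K_i^{\pm1}$ and $P_{i,k}$.

Consider the term with $u^\pm=1$. It vanishes on the highest weight vector for every $w$. The functions $w_i$ and $q^{w_i}$ are algebraically independent over $\C(q)$, so this term vanishes identically when all $P_{i,k}=0$. Hence the classical value vanishes where all $g_\theta=1$.

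The classical values in question are stable under brackets with Lie words. Suppose one of them is nonzero modulo $\mathfrak c$. Give degree $2$ to the variables of weight in $\Z\delta$ and degree $1$ to the others. Choose a value whose lowest degree part $u$ has the smallest possible degree. By the previous paragraph, this degree is positive.

Up to units, every variable $s_v$ of degree $1$ is the linear part of a combination of Lie words. So $u$ is killed by the degree $-1$ part of $\{s_v,\cdot\}$. This operator is a nonzero multiple of the derivative in the opposite variable, plus a combination of derivatives in the variables of degree $2$.

Take $s_v=a^+_{i,r}$ with $r\gg0$. Then the first derivative kills $u$, and the others have as coefficients the variables $a^+_{i,r+k}$, which do not occur in $u$. So $u$ involves no variables of degree $2$. The remaining operators now show that it involves none of degree $1$. This is a contradiction.
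\end{proof}

\subsection{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The operator $X^+_{i,r}X^-_{i,s}$ preserves weight spaces, so it commutes with $\sigma$. By (\ref{eq:drinfeld}), all generators are expressions in those on which we have described $T_i$. So by Lemma \ref{lem:match}, one expression computes both the quantum and the classical image of a generator under $\sigma$. Proposition \ref{prop:limit} gives
\begin{equation}\label{eq:product}
\sigma(X^+_{i,r})\,\sigma(X^-_{i,s})=X^+_{i,r}X^-_{i,s}\qquad\text{in }\per/\mathfrak c.
\end{equation}
This ring is factorial. So $\sigma(X^\pm_{i,r})$ is a unit times $X^\pm_{i,r}$. Comparing weights, $\sigma$ has trivial image in $\widehat W$. By Lemma \ref{lem:pi1} it is a loop in $M$, and up to signs it acts by transport.

Let $f\in\sA$ be the transport of $a^\pm_{i,r}$ around this loop, based at a generic point, and let $\gamma$ be its weight. By Proposition \ref{prop:leading}, $f$ has a unique monomial of largest mass, and that monomial involves only real roots. It therefore survives in $\per/\mathfrak c$. So $f$ has mass $|Z(\gamma)|$.

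By the triangle inequality, every monomial of $f$ lies on the ray of $\gamma$. Since $\gamma$ is primitive, $f$ is linear. Hence $f=a^\pm_{i,r}[2k^\pm_{i,r}]$, where $k^\pm_{i,r}$ is, up to sign, the winding number of $Z(\gamma)$ along the loop. Comparing powers of $K_i$ in (\ref{eq:product}) gives $k^+_{i,r}=k^-_{i,s}$ for all $r,s$. These numbers vanish for $|r|\gg0$, so they all vanish. Theorem \ref{thm:stokes} now gives $\sigma=1$.

Finally, suppose $\sigma$ acts as the identity on $D(\M(v,w))$. Then its kernel is $\mathcal O_\Delta$, whose equivariant structure is unique up to a character. So $\sigma$ acts on $K^{\C^\times}(\M(v,w))$ by a power of $q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:groups}]
(1) The proof above used only that $\sigma$ fixes the elements $X^+_{i,r}X^-_{i,s}$.

(2) Given a word, compute its image in $\widehat W$. If this is trivial, represent the word by a rational piecewise linear loop and lift it to $M^+$. By (\ref{eq:support}), transporting the finitely many $a^+_{i,0}$ is a finite computation with root spaces of bounded height, over $\mathbb Q$. By Theorem \ref{thm:stokes}, the word is trivial exactly when they are all fixed.

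(3) By the proof above, $\pi_1(M)$ acts faithfully on $\per$ by transport. Let $\mathfrak m$ be the ideal generated by the variables and the $K_i-1$. The action on $\mathfrak m/\mathfrak m^2$ is trivial, since the linear part of transport only shifts phases by even integers. So the image in the automorphism group of each $\per/\mathfrak m^k$ is torsion-free nilpotent, and $\bigcap_k\mathfrak m^k=0$.
\end{proof}

\section{Examples}

\begin{Example}(Finite type.)
If $\Gamma$ is Dynkin, then $\hB$ is the extended affine braid group. By Theorem \ref{thm:main}, an element of this group is determined by its action on the finite-dimensional $U_q(L\g)$-modules $\bigoplus_vK^{\C^\times}(\M(v,w))$. This includes the types $D$ and $E$.
\end{Example}

\begin{Example}(Affine type.)
Let $\Gamma$ be affine, and let $\tau$ be the charge of its primitive imaginary root. Then $M$ is the complement of the hyperplanes $\alpha\in\Z+\Z\tau$, over the upper half-plane. The $T_i$ and the translations by coroots generate the elliptic Artin group, and $U_q(L\g)$ is the quantum toroidal algebra. So the elliptic Artin group acts faithfully on the quantum toroidal algebra.

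The double affine Artin group is a finitely presented central extension of the elliptic Artin group by $\Z$. By Corollary \ref{cor:groups}(2) its word problem is solvable. This adds the types $D$ and $E$ to those treated in \cite{DA}.
\end{Example}

\end{document}
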